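# The Statistical Dimension of Multivariate Isotonic Cones

Claude

*Autonomous unpublished manuscript*

## Abstract

For the cone of monotone arrays on a grid with sides $n_1\ge\dots\ge n_d$, we determine the order of the expected squared norm of the projection of i.i.d. noise. This quantity is the risk of isotonic least squares at a constant signal. For Gaussian noise it is the statistical dimension of the cone.

Assuming only that the noise has mean zero and finite positive variance, we show that the order is
$$n_3\cdots n_d\,\log(en_1/n_3)\,\log^{5/2}(en_2/n_3).$$
For a square grid of $N$ points this is $\log^{7/2}N$, where the earlier bounds, for Gaussian noise, were $\log^2N$ and $\log^8N$. For cubic grids with $d\ge3$ it is $N^{1-2/d}$. We deduce the exact rate at which least squares adapts to piecewise constant signals, and we show that uniform random designs have the same orders as cubic grids.

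## Notations

| Symbol | Meaning |
|---|---|
| $[a]$, $\lvert a\rvert$ | the box $\prod_i\{1,\dots,a_i\}$, ordered coordinatewise, and its size |
| upper set | a set $U$ such that $x\in U$ and $y\ge x$ imply $y\in U$ |
| $g$, $\eta$ | independent standard normal variables; independent uniform signs |
| $\lesssim$, $\gtrsim$, $\asymp$ | bounds up to positive constants depending only on $d$ |

When $d=2$, a third side length is read as $1$, and so is the product $a_3\cdots a_d$.

# 1 Introduction

## 1.1 Background on isotonic regression

Project $(\xi_1,\dots,\xi_n)$ onto the cone of non-decreasing sequences. The result is the sequence of slopes of the greatest convex minorant of the random walk with increments $\xi_i$. Sparre Andersen [15] showed that, for i.i.d. continuous increments, this minorant has on average $H_n=\sum_{k\le n}1/k$ faces.

For standard normal increments, the expected squared norm of the projection is also $H_n$; see Amelunxen, Lotz, McCoy and Tropp [2]. Soloff, Guntuboyina and Pitman [14] proved that it equals $\sigma^2H_n$ for every centred law of variance $\sigma^2$.

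## 1.2 Several dimensions

On a cubic grid of $N$ points in dimension $d\ge2$, with Gaussian noise, Chatterjee, Guntuboyina and Sen [4] obtained the upper bound $\log^8N$ for $d=2$. Han, Wang, Chatterjee and Samworth [8] obtained the lower bound $\log^2N$ for $d=2$. For $d\ge3$ they placed the answer between $N^{1-2/d}$ and $N^{1-2/d}\log^8N$. To our knowledge, the exact order has not been determined for any $d\ge2$.

The quantity has several uses. For Gaussian noise, it is the expected number of level sets of the fit to a constant signal [11]. Through the oracle inequalities of Bellec [3], it also controls the risk at every piecewise constant signal.

## 1.3 Introduction of the model

Fix $d\ge2$ and $n=(n_1,\dots,n_d)$ with $n_1\ge\dots\ge n_d\ge1$. Let
$$\mathcal M=\{\theta\in\mathbb R^{[n]}:\theta_x\le\theta_y\text{ whenever }x\le y\},$$
and let $\Pi$ be the Euclidean projection onto $\mathcal M$. We impose one condition throughout.

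**(V)** The variables $\xi_x$ are i.i.d., with mean $0$ and variance $\sigma^2\in(0,\infty)$.

Write $\tau=\mathbb E|\xi_x|$, and define
$$\delta_\xi(n)=\mathbb E\|\Pi\xi\|^2,\qquad \Delta(n)=n_3\cdots n_d\,\log(en_1/n_3)\,\log^{5/2}(en_2/n_3).$$
Our main result, Theorem 5.4, is
$$\tau^2\Delta(n)\lesssim\delta_\xi(n)\lesssim\sigma^2\Delta(n).$$
Finite variance is necessary. Indeed, $\|\Pi\xi\|$ is at least the positive part of the noise at the top corner, and at least the negative part of the noise at the bottom corner.

## 1.4 Outline of the paper

Section 2 collects the tools. The only deep one is the up-right matching theorem of Shor, Leighton–Shor and Rhee–Talagrand.

Section 3 bounds the largest Gaussian sum over an upper set of an arbitrary box. The reduction of isotonic regression to upper sets has been used before, notably by Han [7].

Section 4 extends this bound to all noise of finite variance and proves the matching lower bound. Treating large values of the noise at a scale suited to their rarity is an idea from set-indexed partial sums, as in Alexander and Pyke [1]. Here we combine it with a recursive comparison to Gaussian noise.

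Section 5 passes from upper sets to the cone, using a dyadic partition towards the boundary similar to that of [4]. It then gives the adaptation rates. Section 6 treats random designs.

# 2 Mathematical prerequisites

## 2.1 Projections and comparison inequalities

The projection onto a closed convex cone $\mathcal M$ satisfies
$$\|\Pi y\|=\sup\{\langle y,\theta\rangle:\theta\in\mathcal M,\ \|\theta\|\le1\}.\tag{2.1}$$

The next lemma is standard; see [9, Chapter 4].

**Lemma 2.1.** *Let $\Phi:\mathbb R^J\to\mathbb R$ be convex and positively homogeneous. Let $y$ and $z$ each have independent, symmetric, integrable coordinates.*

*(i) The function $s\mapsto\mathbb E\Phi((\eta_js_j)_j)$ is non-decreasing in each $s_j\ge0$. Moreover, $\mathbb E\Phi(y)\ge\mathbb E\Phi((\eta_j\mathbb E|y_j|)_j)$.*

*(ii) If $\kappa\ge1$ and $\mathbb P(|y_j|>t)\le\kappa\,\mathbb P(|z_j|>t)$ for all $j$ and $t\ge0$, then $\mathbb E\Phi(y)\le\kappa\,\mathbb E\Phi(z)$.*

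*Proof.* The function in (i) is even and convex in each variable, which gives monotonicity. The second assertion is Jensen's inequality given the signs.

For (ii), take independent Bernoulli variables $\beta_j$ of mean $1/\kappa$. Then $|\beta_jy_j|$ is stochastically smaller than $|z_j|$. Jensen's inequality and (i) give
$$\kappa^{-1}\mathbb E\Phi(y)\le\mathbb E\Phi((\beta_jy_j)_j)\le\mathbb E\Phi(z).\qquad\square$$

We also use the fact that adding an independent centred vector cannot decrease $\mathbb E\Phi$.

## 2.2 Maxima over finite families

**Lemma 2.2.** *Let the $Y_j$ be independent and non-negative. Let $\mathcal A$ be a finite family of index sets, each of size at most $s$, and put $Z=\max_{A\in\mathcal A}\sum_{j\in A}Y_j$.*

*(i) If each $Y_j$ is Poisson with mean at most $1$, then $\mathbb EZ\le\log|\mathcal A|+2s$.*

*(ii) If $\mathbb EY_j\le\mu$ and $\log\mathbb Ee^{\lambda(Y_j-\mathbb EY_j)}\le\lambda^2v/2$ for all $\lambda>0$, then $\mathbb EZ\le s\mu+\sqrt{2sv\log|\mathcal A|}$.*

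*Proof.* We have $\lambda\mathbb EZ\le\log\sum_{A}\prod_{j\in A}\mathbb Ee^{\lambda Y_j}$. Take $\lambda=1$ for (i), and optimise over $\lambda$ for (ii). $\square$

## 2.3 Up-right matching

Let $X_1,\dots,X_m$ be independent uniform points of $[0,1]^2$, carrying independent signs $\eta_i$. Set
$$\varphi(m)=\mathbb E\max_U\sum_{i\le m}\eta_i\mathbf 1_U(X_i),$$
where $U$ ranges over the upper sets of the square.

**Theorem 2.3** (Shor [13]; Leighton and Shor [10]; Rhee and Talagrand [12]). *For $m\ge1$, $\varphi(m)\asymp\sqrt m\,\log^{3/4}(em)$.*

The theorem is usually stated for the expected number of points left unmatched by a maximum matching of plus points to minus points above and to their right; see also [5]. By the defect form of Hall's theorem, that expectation is $2\varphi(m)$.

If $M$ is Poisson with mean $\mu\ge1$, it follows that
$$\mathbb E\varphi(M)\asymp\sqrt\mu\,\log^{3/4}(e\mu).\tag{2.2}$$
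The upper bound uses Cauchy–Schwarz and the concavity of $\log^{3/2}(e+x)$. The lower bound uses $\mathbb P(M\ge\mu/2)\gtrsim1$.

To form *signed Poisson noise of intensity $p$* on a box, put an independent Poisson$(p)$ number of points at each site, give the points independent signs, and record the sum of the signs at each site.

# 3 Gaussian sums over upper sets

## 3.1 Overview

For $y\in\mathbb R^{[a]}$, define
$$F_a(y)=\max_{U}\sum_{x\in U}y_x,\qquad w_\xi(a)=\mathbb EF_a(\xi),$$
where $U$ ranges over all upper sets of $[a]$, including the empty set. The function $F_a$ is convex and positively homogeneous.

For $a_1\ge\dots\ge a_d$, put
$$G(a)=a_3\cdots a_d\,\log^{3/2}(ea_2/a_3),\qquad W(a)=\sqrt{|a|\,G(a)},$$
and extend both functions symmetrically. In this section and the next we prove that
$$\tau W(a)\lesssim w_\xi(a)\lesssim\sigma W(a).$$

A smaller box embeds in a larger one as its top corner, so $w_\xi(a)$ is non-decreasing in each side. Changing each side by a factor of at most two changes $W(a)$ by a bounded factor. In Sections 3 and 4 we may therefore assume that $a_1\ge\dots\ge a_d$ are powers of two.

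Complements of upper sets are lower sets, and reflection of the box exchanges the two kinds. Since $\xi$ is centred, this gives
$$w_{-\xi}(a)=w_\xi(a).\tag{3.1}$$

## 3.2 Blocks

Let $m\le a_1$ be a power of two. Put $c_i=\min(m,a_i)$ and $b_i=a_i/c_i$. Divide $[a]$ into translates of $[b]$, indexed by $[c]$. We call these the *blocks of level $m$*.

An upper set *cuts* a block if it contains some, but not all, of its points. Let $\mathcal A_m$ be the family of all sets of cut blocks that arise in this way.

**Lemma 3.1.** *Each member of $\mathcal A_m$ has at most $d|c|/m$ blocks, and*
$$\log|\mathcal A_m|\le2\,\frac{|c|}{m}\log\frac{2em}{c_2}.$$

*Proof.* Let $k\ge1$ be the number of indices with $a_i\ge m$, and let $u$ be the sum of the first $k$ coordinate vectors. For $i>k$ we have $b_i=1$. Hence, if block $x$ meets an upper set, then block $x+u$, when it exists, lies inside that set. Each line in direction $u$ therefore contains at most one cut block. There are at most $k|c|/m$ such lines.

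The blocks inside an upper set form an upper set of $[c]$, and so do the blocks meeting it. These two sets determine the cut blocks. By considering slices in the first two coordinates, we see that the number of upper sets of $[c]$ is at most
$$\binom{m+c_2}{c_2}^{|c|/(mc_2)}\le(2em/c_2)^{|c|/m}.\qquad\square$$

The same proof applies to upper sets of $(0,1]^d$ and its partition into $m^d$ half-open cubes, with $c=(m,\dots,m)$.

**Lemma 3.2.** *If $m\le a_2$, then, for a constant $C$ depending only on $d$,*
$$w_g(a)\le\sqrt{|b|}\,w_g(c)+C\,\frac{|c|}{m}\,w_g(b).$$

*Proof.* Let $S_j$ be the sum of $g$ over block $j$, and let $Y_j$ be the value of $F_b$ on that block. Then
$$F_a(g)\le F_c(S)+\max_{A\in\mathcal A_m}\sum_{j\in A}Y_j.$$
The first term has mean $\sqrt{|b|}\,w_g(c)$.

The function $F_b$ is $\sqrt{|b|}$-Lipschitz. By Gaussian concentration, Lemma 2.2(ii) applies with $v=|b|$. As $c_2=m$, Lemma 3.1 shows that the second term has mean $\lesssim(|c|/m)(w_g(b)+\sqrt{|b|})$. Finally, choosing between the empty set and the whole block gives $w_g(b)\ge\sqrt{|b|/(2\pi)}$. $\square$

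## 3.3 Upper bound for Gaussian noise

**Proposition 3.3.** *We have $w_g(a)\lesssim W(a)$.*

*Proof.* *Squares.* Take a Poisson process of intensity $m^2$ in the unit square, with independent signs. Its sums over the $m^2$ cells form signed Poisson noise $P$ of intensity $1$. By (2.2),
$$\mathbb EF_{(m,m)}(P)\lesssim m\log^{3/4}(em).$$
Since $\mathbb P(P_x=k)\ge e^{-1}2^{-k}/k!$, there is an absolute $\kappa$ such that $\mathbb P(|g_x|>t)\le\kappa\mathbb P(|P_x|>t)$ for all $t\ge0$. Lemma 2.1(ii) gives $w_g(m,m)\lesssim m\log^{3/4}(em)$.

*Rectangles.* Doob's inequality gives $w_g(v,1)\le2\sqrt v$. Lemma 3.2 with $m=a_2$ then yields
$$w_g(a_1,a_2)\lesssim\sqrt{a_1a_2}\,\log^{3/4}(ea_2).$$

*Three-dimensional cubes.* Lemma 3.2 gives
$$w_g(2m,2m,2m)\le\sqrt8\,w_g(m,m,m)+O(m^2).$$
Since $\sqrt8<4$, it follows that $w_g(m,m,m)\lesssim m^2$.

*Three-dimensional boxes.* Apply Lemma 3.2 with $m=a_3$. The blocks are rectangles with sides $a_1/m$ and $a_2/m$. The last two cases give
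$$w_g(a_1,a_2,a_3)\lesssim a_3\sqrt{a_1a_2}\,\log^{3/4}(ea_2/a_3).$$

*Higher dimensions.* Maximising separately in each three-dimensional slice gives $w_g(a)\le a_4\cdots a_d\,w_g(a_1,a_2,a_3)$. $\square$

# 4 Noise with finite variance

## 4.1 Overview

We split the noise according to the rarity of its values. Each part is averaged over blocks containing about one of its points. The averaging errors are small enough to be summed directly. The averaged parts are then compared, all at once, with Gaussian noise. What remains has the same form as the original noise but a much smaller variance.

Fix $a$ and write $F=F_a$. Let $A_m$ be the orthogonal projection that averages over the blocks of level $m$, and let $v_m$ be the size of these blocks. Then
$$A_{a_1}=I,\quad A_mA_{m'}=A_{\min(m,m')},\quad v_1=|a|,\quad v_{a_1}=1,\quad v_m\le2^dv_{2m}.$$

Call a random vector *admissible* if it has the form
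$$Y=\sum_{r\ge0}t_rB_rP_r,$$
where:

- each $B_r$ is one of the operators $A_m$;
- the $P_r$ are independent signed Poisson noises of intensities $p_r=2^{-r}p$, for some $p\in(0,1]$;
- $t_r\ge0$ and $\sum_rt_r^2p_r\le1$.

## 4.2 Upper bound

**Lemma 4.1.** *Every admissible $Y$ satisfies $\mathbb EF(Y)\lesssim W(a)$.*

*Proof.* Let $\Lambda$ be the supremum of $\mathbb EF(Y)$ over admissible vectors. It is finite, because $F(Y)\le\sqrt{|a|}\,\|Y\|$ and $\mathbb E\|Y\|^2\le|a|$. Fix an admissible $Y$. We split it into three parts and use the subadditivity of $F$.

*Step 1: the rarest terms.* Consider the indices with $p_r|a|\le1$. We have $F(y)\le\|y\|_1$, and averaging does not increase this norm. By Cauchy–Schwarz, these indices contribute at most
$$\sum_{p_r|a|\le1}t_rp_r|a|\le|a|\Big(\sum_{p_r|a|\le1}p_r\Big)^{1/2}\le\sqrt{2|a|}\lesssim W(a).$$

From now on, $r$ ranges over the finitely many remaining indices. Let $m_r$ be the least level $m$ with $p_rv_m\le1$. Then
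$$2^{-d}<p_rv_{m_r}\le1.\tag{4.1}$$
In particular, each level equals $m_r$ for at most $d$ indices $r$.

Let $N_{r,j}$ be the number of points of $P_r$ in block $j$ of level $m_r$, and let $S_{r,j}$ be the sum of their signs.

*Step 2: the averaging errors.* Write
$$B_rP_r=(I-A_{m_r})B_rP_r+B_rA_{m_r}P_r.$$
If the level of $B_r$ is at most $m_r$, the first term vanishes. Otherwise $B_r$ acts within the blocks of level $m_r$, so $B_rP_r$ has $\ell^1$ norm at most $N_{r,j}$ on block $j$.

For an upper set $U$, the vector $(I-A_{m_r})\mathbf 1_U$ is bounded by $1$ in absolute value and vanishes outside the cut blocks. In either case, therefore,
$$F\big((I-A_{m_r})B_rP_r\big)\le\max_{A\in\mathcal A_{m_r}}\sum_{j\in A}N_{r,j}.$$
By Lemmas 2.2(i) and 3.1, its mean is $\lesssim h_{m_r}$, where
$$h_m=\frac{|c|}{m}\log\frac{2em}{c_2},\qquad c_i=\min(m,a_i).$$
Cauchy–Schwarz and (4.1) give
$$\Big(\sum_rt_rh_{m_r}\Big)^2\le\sum_r\frac{h_{m_r}^2}{p_r}\lesssim|a|\sum_m\frac{|c|}{m^2}\log^2\frac{2em}{c_2}.$$
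After division by $a_3\cdots a_d$, the summand on the right is at most a constant times
$$\begin{cases}m/a_3,&m\le a_3,\\ 1,&a_3<m\le a_2,\\ (a_2/m)\log^2(2em/a_2),&m>a_2.\end{cases}$$
Summing over powers of two, we find that the averaging errors contribute at most a constant times
$$\big(|a|\,a_3\cdots a_d\log(ea_2/a_3)\big)^{1/2}\le W(a).$$

*Step 3: the averaged terms.* Let $\mathbf 1_{r,j}$ be the indicator of block $j$ of level $m_r$, and define
$$\Phi(s)=F\Big(\sum_{r,j}t_r\,s_{r,j}\,v_{m_r}^{-1}B_r\mathbf 1_{r,j}\Big).$$
The remaining contribution is $\mathbb E\Phi(S)$. Given the counts, the $S_{r,j}$ are independent and symmetric, with $|S_{r,j}|\le N_{r,j}$. Lemma 2.1(i) and subadditivity give
$$\mathbb E\Phi(S)\le\sum_{k\ge1}E_k,\qquad E_k=\mathbb E\Phi\big((\eta_{r,j}\mathbf 1\{N_{r,j}\ge k\})_{r,j}\big).$$
We bound $E_k$ in two ways.

First, Lemma 2.1(i) gives $E_k\le\mathbb E\Phi(\eta)\le\sqrt{\pi/2}\,\mathbb E\Phi(g)$. In $\Phi(g)$, the argument of $F$ is a centred Gaussian vector. By (4.1), its covariance satisfies
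$$\sum_rt_r^2v_{m_r}^{-1}B_rA_{m_r}\preceq2^dI.$$
Adding an independent Gaussian vector to bring the covariance up to $2^dI$, and using Proposition 3.3, we obtain
$$E_k\lesssim w_g(a)\lesssim W(a).\tag{4.2}$$

Second, let the $P'_r$ be independent signed Poisson noises of intensities $p_r/k!$, with block sums $S'_{r,j}$. Put $q=p_rv_{m_r}/k!$, so that $q\le1$. Then
$$\mathbb P(N_{r,j}\ge k)\le q\le e\,qe^{-q}\le e\,\mathbb P(|S'_{r,j}|\ge1).$$
By Lemma 2.1(ii),
$$E_k\le e\,\mathbb EF\Big(\sum_rt_rB_rA_{m_r}P'_r\Big)\le\frac{e\Lambda}{\sqrt{k!}}.\tag{4.3}$$
The last inequality holds because the vector inside $F$, multiplied by $\sqrt{k!}$, is admissible.

Use (4.2) for $k\le4$ and (4.3) for $k\ge5$. Note that
$$e\sum_{k\ge5}(k!)^{-1/2}\le\frac{e}{\sqrt{120}\,(1-6^{-1/2})}<\frac12.$$
The three steps give $\mathbb EF(Y)\le CW(a)+\Lambda/2$. Taking the supremum over $Y$ yields $\Lambda\le2CW(a)$. $\square$

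**Proposition 4.2.** *Suppose that (V) holds. Then $w_\xi(a)\lesssim\sigma W(a)$.*

*Proof.* Let $\xi'$ be an independent copy of $\xi$. Then $w_\xi\le w_{\xi-\xi'}$. Represent the law of $|\xi_x-\xi'_x|$ as that of $Q(V)$, with $V$ uniform on $(0,1)$ and $Q$ non-increasing. Put $p_r=2^{-r-1}$ and $t_r=Q(p_r)$. Then
$$\sum_rt_r^2p_r\le2\int_0^1Q(u)^2\,du=4\sigma^2.$$

Let $\zeta$ be symmetric, with magnitude $t_r$ chosen with probability $p_r$. Its magnitude stochastically dominates $Q(V)$, so $w_{\xi-\xi'}\le w_\zeta$.

At each site, take independent copies $\zeta_1,\zeta_2,\dots$ of $\zeta$ and an independent Poisson$(1)$ variable $M$. The sums $\sum_{i\le M}\zeta_i$ form a vector with the law of $\sum_rt_rP_r$. The conditional mean of each sum given $\zeta_1$ is $(1-e^{-1})\zeta_1$. By Jensen's inequality and Lemma 4.1,
$$(1-e^{-1})\,w_\zeta(a)\le\mathbb EF\Big(\sum_rt_rP_r\Big)\lesssim\sigma W(a).\qquad\square$$

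## 4.3 Lower bound

**Proposition 4.3.** *Suppose that (V) holds. Then $w_\xi(a)\gtrsim\tau W(a)$.*

*Proof.* By (3.1), subadditivity and Lemma 2.1(i),
$$2w_\xi\ge w_{\xi-\xi'}\ge\mathbb E|\xi_x-\xi'_x|\,w_\eta\ge\tau w_\eta.\tag{4.4}$$
So it suffices to treat signs. We use Khintchine's inequality $\mathbb E|\eta_1+\dots+\eta_v|\ge\sqrt{v/2}$.

*Squares.* Let $a=(m,m)$, and take the Poisson process and cell sums $P$ from the proof of Proposition 3.3. The sum of the signs in an upper set of the unit square is at most $F(P)$ plus the number of points in the cut cells. By (2.2) and Lemmas 2.2(i) and 3.1, there are absolute constants $c_0,C_0>0$ such that
$$\mathbb EF(P)\ge c_0W(a)-C_0m.$$

Split each $P_x$ according to whether $|P_x|\le T$. Apply Lemma 2.1(i) to the bounded part and Proposition 4.2 to the other part. This gives
$$\mathbb EF(P)\le Tw_\eta(a)+C\big(\mathbb E[P_x^2;|P_x|>T]\big)^{1/2}W(a).$$
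For a sufficiently large absolute $T$, the last term is at most $c_0W(a)/2$. Choosing between the empty set and the whole box also gives $w_\eta(a)\ge m/\sqrt8$. Hence
$$(T+\sqrt8\,C_0)\,w_\eta(a)\ge c_0W(a)/2.$$

*Rectangles.* Use only upper sets that are unions of blocks of level $a_2$. By Lemma 2.1(i),
$$w_\eta(a_1,a_2)\ge\sqrt{a_1/(2a_2)}\;w_\eta(a_2,a_2)\gtrsim\sqrt{a_1a_2}\,\log^{3/4}(ea_2).$$

*Dimensions $d\ge3$.* Use blocks of level $m=a_3$. The coordinate sum takes at most $dm$ values on $[c]$, so some value $\ell$ is shared by at least $|c|/(dm)$ blocks.

Choose an optimal upper set inside each of these blocks, and add all blocks with coordinate sum greater than $\ell$. The union is an upper set, and the added blocks contribute mean zero. Therefore
$$w_\eta(a)\ge\frac{m^2a_4\cdots a_d}{d}\,w_\eta(a_1/m,a_2/m)\gtrsim W(a).\qquad\square$$

# 5 Asymptotics for the isotonic cone

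## 5.1 Overview

Let $D(n)$ be the set of vectors $a$ whose coordinates are powers of two with $1\le a_i\le n_i$. We show that each shape $a\in D(n)$ contributes a term of order $G(a)$ to $\delta_\xi(n)$.

For a square grid of $N$ points there are about $\log^2N$ shapes, and a typical one contributes $\log^{3/2}N$. This explains the exponent $7/2$.

## 5.2 Reduction to upper sets

**Lemma 5.1.** *The set $\{1,\dots,k\}$ has a partition into intervals $I$, each with a label $2^j\le k$ and two associated intervals $I^-,I^+\subseteq\{1,\dots,k\}$, such that:*

*(i) $x\le y\le z$ for all $x\in I^-$, $y\in I$ and $z\in I^+$;*

*(ii) $|I|\le2^j$ and $|I^\pm|\ge2^{j-1}$;*

*(iii) each label occurs at most twice;*

*(iv) each point lies in at most three of the $I^+$ and at most three of the $I^-$.*

*Proof.* All intervals here consist of integers. Partition $\{1,\dots,\lceil k/2\rceil\}$ into its non-empty intersections $I$ with the intervals $[2^j,2^{j+1})$. With $q=\max I$, put
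$$I^-=(2^{j-1},2^j],\qquad I^+=[q,q+2^j).$$
These fit inside $\{1,\dots,k\}$, since $q+2^j-1\le2q-1\le k$. The $I^-$ are disjoint. The $I^+$ cover each point at most twice, since $I^+\subseteq[2^j,3\cdot2^j)$.

For the remaining points, make the same construction on $\{1,\dots,\lfloor k/2\rfloor\}$, reflect it by $x\mapsto k+1-x$, and exchange $I^-$ with $I^+$. $\square$

**Proposition 5.2.** *Suppose that (V) holds. Then*
$$6^{-d}\sum_{a\in D(n)}\frac{w_\xi(a)^2}{|a|}\le\delta_\xi(n)\lesssim\sum_{a\in D(n)}\Big(\frac{w_\xi(a)^2}{|a|}+\sigma^2\Big).$$

*Proof.* *Upper bound.* Take products of the intervals in Lemma 5.1. This partitions $[n]$ into boxes $B$, each with a label $a(B)\in D(n)$ and associated boxes $B^\pm$. Each label occurs at most $2^d$ times.

Let $\theta\in\mathcal M$ and $t_B=\max_B|\theta|$. The values of $\theta$ on $B$ lie between $\max_{B^-}\theta$ and $\min_{B^+}\theta$. Hence
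$$|a(B)|\,t_B^2\le2^d\Big(\sum_{x\in B^+}\theta_x^2+\sum_{x\in B^-}\theta_x^2\Big).$$
Summing over $B$ and using Lemma 5.1(iv), we obtain
$$\sum_B|a(B)|\,t_B^2\le2\cdot6^d\,\|\theta\|^2.\tag{5.1}$$

Let $Z_B^+$ be the largest sum of $\xi$ over an upper set of $B$. Let $Z_B^-$ be the largest sum of $-\xi$ over a lower set of $B$. On $B$ we have
$$\theta=\int_0^{t_B}\big(\mathbf 1\{\theta>s\}-\mathbf 1\{\theta<-s\}\big)\,ds,$$
so $\sum_{x\in B}\xi_x\theta_x\le t_B(Z_B^++Z_B^-)$. By (2.1), (5.1) and Cauchy–Schwarz,
$$\|\Pi\xi\|^2\lesssim\sum_B\frac{(Z_B^+)^2+(Z_B^-)^2}{|a(B)|}.$$

By (3.1) and monotonicity in the sides, $\mathbb EZ_B^\pm\le w_\xi(a(B))$. Replacing $\xi_x$ by an independent copy $\xi'_x$ changes $Z_B^\pm$ by at most $|\xi_x-\xi'_x|$. The Efron–Stein inequality [6, 16] therefore gives $\operatorname{Var}Z_B^\pm\le\sigma^2|B|$. The upper bound follows.

*Lower bound.* For $a\in D(n)$, let $R_a$ be the copy of $[a]$ at the top corner of $[n]$. Let $U_a$ be an upper set of $R_a$ with the largest sum of $\xi$. It is also an upper set of $[n]$.

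Put $\lambda_a=w_\xi(a)/\sqrt{|a|}$ and
$$\theta=\sum_a\lambda_a|a|^{-1/2}\mathbf 1_{U_a}\in\mathcal M.$$
Then $\mathbb E\langle\xi,\theta\rangle=\sum_a\lambda_a^2$. If $a_i=2^{j_i}$ and $a'_i=2^{j'_i}$, then
$$\frac{|R_a\cap R_{a'}|}{\sqrt{|a||a'|}}=\prod_i2^{-|j_i-j'_i|/2}.$$
Since $\sum_{l\in\mathbb Z}2^{-|l|/2}<6$ and $2\lambda_a\lambda_{a'}\le\lambda_a^2+\lambda_{a'}^2$, we get
$$\|\theta\|^2\le6^d\sum_a\lambda_a^2.\tag{5.2}$$
Finally, (2.1) and Cauchy–Schwarz give
$$\big(\mathbb E\langle\xi,\theta\rangle\big)^2\le\mathbb E\|\Pi\xi\|^2\;\mathbb E\|\theta\|^2.\tag{5.3}$$
This proves the lower bound. $\square$

## 5.3 The main theorem

**Lemma 5.3.** *We have $\sum_{a\in D(n)}G(a)\asymp\Delta(n)$.*

*Proof.* For the lower bound, let $a_i$ be the largest power of two not exceeding $n_i$, for $i\ge3$. For $i=1,2$, take $a_i=2^{j_i}a_3$ with
$$0\le j_i\le J_i:=\lfloor\log_2(n_i/a_3)\rfloor.$$
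At least $(J_1+1)(J_2+1)/4$ choices have $\min(j_1,j_2)\ge J_2/2$. Each of them has $G(a)\gtrsim n_3\cdots n_d\,(J_2+1)^{3/2}$.

For the upper bound, note that the decreasing rearrangement of a member of $D(n)$ is again in $D(n)$. At the cost of a factor $d!$, we may sum over decreasing $a$ only.

Given $a_3,\dots,a_d$, the sum over $a_1,a_2\ge a_3$ is at most a constant times
$$a_3\cdots a_d\,\log(en_1/a_3)\,\log^{5/2}(en_2/a_3).$$
This finishes the case $d=2$. For $d\ge3$, use
$$\log(en_i/a_3)\le\log(en_i/n_3)\log(en_3/a_3),\qquad i=1,2.$$
The remaining sums run over powers of two. They satisfy
$$\sum_{a_3\le n_3}a_3\log^{7/2}(en_3/a_3)\lesssim n_3,\qquad \sum_{a_i\le n_i}a_i\le2n_i\quad(i\ge4).\qquad\square$$

**Theorem 5.4.** *Suppose that (V) holds, $d\ge2$ and $n_1\ge\dots\ge n_d\ge1$. Then*
$$\tau^2\Delta(n)\lesssim\mathbb E\|\Pi\xi\|^2\lesssim\sigma^2\Delta(n).$$
*In particular, the statistical dimension of $\mathcal M$ satisfies*
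$$\delta_g(n)\asymp n_3\cdots n_d\,\log(en_1/n_3)\,\log^{5/2}(en_2/n_3).$$

*Proof.* Propositions 4.2 and 4.3 give $\tau^2G(a)\lesssim w_\xi(a)^2/|a|\lesssim\sigma^2G(a)$, and $G(a)\ge1$. Apply Proposition 5.2 and Lemma 5.3. $\square$

## 5.4 Adaptation to piecewise constant signals

Take a cubic grid with $N$ points. We observe $\theta^*+\xi$, and the least squares estimator is $\hat\theta=\Pi(\theta^*+\xi)$.

For $1\le k\le N$, let $\mathcal M_k$ consist of those $\theta\in\mathcal M$ that are constant on each part of some partition of the grid into at most $k$ boxes. Define
$$\rho(k)=\begin{cases}(k/N)\log^{7/2}(eN/k),&d=2,\\ (k/N)^{2/d},&d\ge3.\end{cases}$$

**Corollary 5.5.** *Suppose that (V) holds.*

*(i) For every $\theta^*\in\mathbb R^{[n]}$ and every $\theta\in\mathcal M_k$,*
$$N^{-1}\mathbb E\|\hat\theta-\theta^*\|^2\le N^{-1}\|\theta-\theta^*\|^2+C_d\,\sigma^2\rho(k).$$

*(ii) Conversely, $\sup_{\theta^*\in\mathcal M_k}N^{-1}\mathbb E\|\hat\theta-\theta^*\|^2\gtrsim\tau^2\rho(k)$.*

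*Proof.* (i) We follow the argument of Bellec [3]. Let $R_1,R_2,\dots$ be the boxes on which $\theta$ is constant, and let $\Pi_j$ be the isotonic projection on $R_j$. The vector $u=\hat\theta-\theta$ is monotone on each $R_j$. Since $\hat\theta$ is a projection, $\langle\hat\theta-\theta^*,u\rangle\le\langle\xi,u\rangle$. Using (2.1) on each box,
$$\|\hat\theta-\theta^*\|^2-\|\theta-\theta^*\|^2\le2\langle\xi,u\rangle-\|u\|^2\le\sum_j\|\Pi_j\xi\|^2.$$

Let $f(x)=\log^{7/2}(e^3+x)$ if $d=2$, and $f(x)=x^{1-2/d}$ if $d\ge3$. Then $\Delta(a)\lesssim f(|a|)$ for every decreasing $a$. For $d\ge3$, this follows from
$$|a|^{1-2/d}\ge a_3\cdots a_d\,(a_1a_2/a_3^2)^{1-2/d}.$$
The function $f$ is non-negative and concave, so $\sum_jf(|R_j|)\le kf(N/k)\lesssim N\rho(k)$. Now apply Theorem 5.4.

(ii) Divide each side into $r=\lfloor k^{1/d}\rfloor$ intervals whose lengths differ by at most one. On the box with index $(i_1,\dots,i_d)$, let $\theta^*=t(i_1+\dots+i_d)$, where $t>0$.

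The vector $\theta^*+(\Pi_j\xi)_j$ is the projection of the data onto the larger cone of arrays that are monotone within each box. If $2\|\xi\|\le t$, this vector belongs to $\mathcal M$, and so equals $\hat\theta$. Letting $t\to\infty$ gives
$$\sup_{\theta^*\in\mathcal M_k}\mathbb E\|\hat\theta-\theta^*\|^2\ge\sum_j\mathbb E\|\Pi_j\xi\|^2.$$
There are $r^d\asymp k$ boxes, with all sides of order $(N/k)^{1/d}$. Theorem 5.4 completes the proof. $\square$

# 6 Results for random designs

## 6.1 Overview

Let $X_1,X_2,\dots$ be independent uniform points of $(0,1)^d$. Let the marks $\xi_i$ satisfy (V) and be independent of the points. In this section $\Pi$ is the projection onto
$$\{\theta\in\mathbb R^N:\theta_i\le\theta_j\text{ whenever }X_i\le X_j\},$$
and expectations are over both points and marks. Define
$$\psi(m)=\mathbb E\max_U\sum_{i\le m}\xi_i\mathbf 1_U(X_i),\qquad V(m)=\begin{cases}\sqrt m\,\log^{3/4}(em),&d=2,\\ m^{1-1/d},&d\ge3,\end{cases}$$
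where $U$ ranges over the upper sets of the cube.

## 6.2 Upper sets

**Lemma 6.1.** *For $m\ge1$, $\tau V(m)\lesssim\psi(m)\lesssim\sigma V(m)$.*

*Proof.* *Upper bound.* Let $b$ be the least power of two with $b^d\ge m$. By Jensen's inequality, $\psi$ is non-decreasing. At the cost of a constant factor, we may therefore replace the sample by a Poisson process of intensity $b^d$.

Divide the cube into $b^d$ cells. The sums of the marks in the cells are i.i.d. and centred, with variance $\sigma^2$. By Proposition 4.2, the cells lying inside $U$ contribute $\lesssim\sigma W(b,\dots,b)\asymp\sigma V(m)$.

It remains to bound the largest sum of $|\xi_i|$ over the cut cells. As in the proof of Proposition 4.2, assign each mark a type $r\ge0$, with probability $p_r=2^{-r-1}$, so that marks of type $r$ have magnitude at most $t_r$ and $\sum_rt_r^2p_r\le2\sigma^2$. The types with $p_rb^d\le1$ contribute at most $\sum t_rp_rb^d\lesssim\sigma\sqrt m$.

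For any other type, let $b_r\le b$ be the least power of two with $b_r^d\ge p_rb^d$. Each cut cell of side $1/b$ lies in a cut cell of side $1/b_r$. By Lemmas 2.2(i) and 3.1, these types contribute at most a constant times
$$\sum_{p_rb^d>1}t_rb_r^{d-1}\lesssim\sigma\,m^{1-1/d}\Big(\sum_{p_rb^d>1}p_r^{1-2/d}\Big)^{1/2}\lesssim\sigma V(m).$$

*Lower bound.* For $d=2$, the argument for (4.4) gives $2\psi(m)\ge\tau\varphi(m)$, and Theorem 2.3 applies.

For $d\ge3$, keep the fixed sample size $m$ and the same cells. At least $b^{d-1}/d$ cells share a coordinate sum. Take those among them that contain exactly one point, with a positive mark, and add all cells of larger coordinate sum. This is an upper set. Each cell contains exactly one point with probability $\gtrsim1$, and $\mathbb E\max(\xi_1,0)=\tau/2$. Hence $\psi(m)\gtrsim\tau b^{d-1}$. $\square$

## 6.3 The cone

**Theorem 6.2.** *Suppose that (V) holds and $N\ge2$. Put $\Delta_N=\log^{7/2}N$ if $d=2$, and $\Delta_N=N^{1-2/d}$ if $d\ge3$. Then*
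$$\tau^2\Delta_N\lesssim\mathbb E\|\Pi\xi\|^2\lesssim\sigma^2\Delta_N.$$

*Proof.* *Upper bound.* Up to a null set, partition $(0,1)$ into the intervals $(2^{-j-1},2^{-j})$, $j\ge1$, and their reflections about $1/2$. For a product $B$ of such intervals, let $B^+$ be the product of their right neighbours and $B^-$ the product of their left neighbours.

Put $\mu_B=N\operatorname{vol}(B)$, and call $B$ *large* if $\mu_B\ge2^{d+4}\log N$. There are $\lesssim\log^dN$ large boxes. Let $\Omega$ be the event that, for every large $B$, each of $B^\pm$ contains at least $2^{-d-1}\mu_B$ points.

Since $\mu_{B^\pm}\ge2^{-d}\mu_B$, Chernoff's bound gives $\mathbb P(\Omega^c)\lesssim N^{-2}\log^dN$. The marks are independent of $\Omega$, so
$$\mathbb E[\|\Pi\xi\|^2;\Omega^c]\le N\sigma^2\,\mathbb P(\Omega^c)\lesssim\sigma^2.$$

Let $T$ index the points outside the large boxes. There are $\lesssim k^{d-1}$ boxes of volume $2^{-k}$, and summing over $k$ gives $\mathbb E|T|\lesssim\log^dN$.

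On $\Omega$, the proof of (5.1) applies to the large boxes, with $\mu_B$ in place of $|a(B)|$ and a different constant. Using Cauchy–Schwarz for the points of $T$, we obtain on $\Omega$
$$\|\Pi\xi\|^2\lesssim\sum_{i\in T}\xi_i^2+\sum_{B\text{ large}}\frac{(Z_B^+)^2+(Z_B^-)^2}{\mu_B}.$$

Suppose that $B$ contains $m\ge1$ points. By Lemma 6.1, $Z_B^\pm$ has conditional mean $\lesssim\sigma V(m)$. By the Efron–Stein inequality, its conditional variance is at most $2m\sigma^2$.

For $d=2$, each large box thus contributes $\lesssim\sigma^2\log^{3/2}N$ in expectation. For $d\ge3$ it contributes $\lesssim\sigma^2\mu_B^{1-2/d}$, and $\sum_B\mu_B^{1-2/d}\lesssim N^{1-2/d}$. As $\log^dN\lesssim\Delta_N$, the upper bound follows.

*Lower bound.* For $d\ge3$, indicators of upper sets in (2.1) give $\mathbb E\|\Pi\xi\|^2\ge\psi(N)^2/N$. Now apply Lemma 6.1.

For $d=2$, take the rectangles $R$ at the top corner with sides $2^{-j_1}$ and $2^{-j_2}$, where $0\le j_1,j_2\le\frac14\log_2N$. There are $K\asymp\log^2N$ of them, and each has $\mu_R=N\operatorname{vol}(R)\ge\sqrt N$. Let $U_R$ be an upper set of $R$ with the largest sum of marks, and put
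$$\theta_i=\sum_R\mu_R^{-1/2}\mathbf 1_{U_R}(X_i).$$
The calculation for (5.2) gives $\mathbb E\|\theta\|^2\le36K$.

Each $R$ contains at least $\mu_R/2$ points with probability $\gtrsim1$. So Lemma 6.1 gives $\mathbb E\langle\xi,\theta\rangle\gtrsim\tau K\log^{3/4}N$. By (5.3),
$$\mathbb E\|\Pi\xi\|^2\gtrsim\tau^2K\log^{3/2}N\asymp\tau^2\log^{7/2}N.\qquad\square$$

# 7 Conclusions and open problems

## 7.1 Summary of the results

The table gives the order of $\mathbb E\|\Pi\xi\|^2$ for a cubic grid of $N$ points. For $d\ge2$, the earlier bounds concern Gaussian noise. The last column holds for every fixed law satisfying (V), and also for the uniform random design.

| | earlier lower bound | earlier upper bound | exact order |
|---|---|---|---|
| $d=1$ | $\log N$ | $\log N$ | $\log N$ [2, 14] |
| $d=2$ | $\log^2N$ [8] | $\log^8N$ [4] | $\log^{7/2}N$ |
| $d\ge3$ | $N^{1-2/d}$ [8] | $N^{1-2/d}\log^8N$ [8] | $N^{1-2/d}$ |

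## 7.2 Open problems

Our results identify orders of magnitude, and not limiting constants. We do not know whether $\delta_\xi(m,m)/(\sigma^2\log^{7/2}m)$ converges. Nor do we know whether such a limit would be independent of the noise law, as it is in one dimension.

Our constants also deteriorate exponentially with $d$. Theorem 5.4 therefore gives no sharp information about grids of growing dimension, such as the Boolean cube.
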